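# Littlewood's conjecture modulo a prime, and sharp forms of the Helson–Cohen and Beurling–Helson theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonempty set $S\subset\mathbb Z/p\mathbb Z$ with $|S|\le p/2$ has Wiener norm at least $\frac1{37}\log|S|$. This settles the Littlewood problem modulo a prime. More generally, an integer-valued function of Wiener norm at most $K$ on a cyclic group is a signed sum of $e^{O(K)}$ indicators of cosets. This is the optimal bound in the idempotent theorem for these groups. We deduce that the symbol of a composition operator of norm $K$ into the Wiener algebra of $\mathbb Z/p\mathbb Z$ is affine outside $e^{O(K)}$ points, which is again optimal. The proofs rest on the ranks of random submatrices of $(f(x+y))$.

## 1. Introduction

For a compact abelian group $G$ with Haar probability measure, the Wiener algebra $A(G)$ has the norm
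$$\|f\|_A=\sum_{\gamma\in\widehat G}|\hat f(\gamma)|,\qquad \hat f(\gamma)=\mathbb E_{x\in G}\,f(x)\overline{\gamma(x)}.$$
We write $\mathbb Z_n=\mathbb Z/n\mathbb Z$. Throughout, $p$ is a prime, $K\ge1$, and $C$ is an absolute constant that may change from line to line.

In their study of composition operators on the Wiener–Dirichlet algebra, Bayart, Finet, Li and Queffélec [2] rely on the Beurling–Helson theorem [3]: on a connected group, a unimodular function whose powers are bounded in $A(G)$ is a multiple of a character. They note that this is a case of Cohen's theorem [4], and they ask for a quantitative version. Quantitative work on this rigidity [8, 10, 15] leads to the three problems below. We determine the correct order of growth in each.

### Littlewood's problem modulo a prime

Konyagin [9] and McGehee, Pigno and Smith [11] proved Littlewood's conjecture: a sum of $N$ distinct characters of the circle has $L^1$ norm $\gg\log N$. A recent preprint of Alsalem [1] announces the strong and inverse forms of that conjecture. These statements concern subsets of $\mathbb Z$. They do not transfer directly to $\mathbb Z_p$, since lifting a set to $\mathbb Z$ can multiply its norm by a factor of order $\log p$.

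Green and Konyagin [5] posed the problem in $\mathbb Z_p$, where it is also called the Littlewood–Gowers problem. The conjecture, stated for all sizes in [8], is that $\|1_S\|_A\gg\log|S|$ whenever $|S|\le p/2$. The best bounds we know of are the following.

- For $|S|=\lfloor p/2\rfloor$, Green and Konyagin obtained $(\log p/\log\log p)^{1/3}$. Sanders [13] improved this to $(\log p)^{1/2}(\log\log p)^{-3/2}$.
- Konyagin and Shkredov [8] proved the conjecture for $|S|\le\exp((\log p/\log\log p)^{1/3})$.
- For arbitrary sizes, a result of Sanders [15] gives $(\log|S|)^{1/3-o(1)}$.

**Theorem 1.** *Let $f:\mathbb Z_p\to\mathbb Z$ differ from every constant function in at least $N\ge1$ places. Then $\|f\|_A\ge\frac1{37}\log N$. In particular,*
$$\|1_S\|_A\ge\tfrac1{37}\log|S|\qquad\text{for all }S\subset\mathbb Z_p\text{ with }1\le|S|\le p/2 .$$

Letting $p\to\infty$ gives another proof of Littlewood's original conjecture.

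### The idempotent theorem

For an integer-valued function $f$ on an abelian group, let $\ell(f)$ be the least $L$ such that $f=\sum_{j=1}^L\pm1_{W_j}$, where the $W_j$ are cosets of subgroups. Repetitions are allowed.

The theorems of Helson [7] and Cohen [4] say that $\ell(f)<\infty$ when $f$ is a Fourier–Stieltjes transform. For finite abelian groups and $\|f\|_A\le K$, Green and Sanders [6] proved $\ell(f)\le\exp\exp O(K^4)$. Sanders [14] improved this to $\exp(K^{4+o(1)})$, and observed that intervals in $\mathbb Z_p$ require exponentially many cosets. We close this gap for all cyclic groups, including Helson's original setting.

**Theorem 2.**

(a) *If $f:\mathbb Z_n\to\mathbb Z$ and $\|f\|_A\le K$, then $\ell(f)\le e^{CK}$.*

(b) *If $\mu$ is a measure on the circle with $\|\mu\|\le K$ and integer Fourier coefficients, then $\ell(\hat\mu)\le e^{CK}$.*

### Composition operators

On the circle, after work of Lebedev [10], Konyagin–Shkredov [8] and Sanders [15], Ohrysko [12] recently proved Kahane's conjecture: growth $o(\log|m|)$ of the $m$-th powers suffices in the Beurling–Helson theorem. That proof uses a continuous real phase, and its constants depend on the phase. On $\mathbb Z_p$ there is no continuity to use, and the available tools were the non-sharp bounds above.

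**Theorem 3.** *Let $H$ be a compact abelian group, such as $\mathbb Z_p$, $\mathbb T$ or $\mathbb T^\infty$, and let $\alpha:\mathbb Z_p\to H$ be any map. Suppose that $C_\alpha:A(H)\to A(\mathbb Z_p)$, $f\mapsto f\circ\alpha$, has norm at most $K$. Then $\alpha$ agrees with an affine map outside a set of at most $e^{CK}$ points.*

All three theorems are optimal apart from the constants. An interval $I$ of length $N\ge2$, in $\mathbb Z$ or in $\mathbb Z_p$ with $p\ge2N$, has norm $O(\log N)$ and $\ell(1_I)=N$. The map $\alpha=1_I:\mathbb Z_p\to\mathbb Z_p$ has $\|C_\alpha\|\le1+2\|1_I\|_A$ and differs from every affine map in at least $N$ places.

### The main inequality

Let $G$ be a finite abelian group of order $n$. Put
$$s(g)=|\operatorname{supp}g|,\qquad k(g)=|\operatorname{supp}\hat g|.$$
For $f:G\to\mathbb Z$ and $0<\rho\le1$, define
$$\kappa_f(\rho)=\min_{b:G\to\mathbb Q}\left(\frac{k(b)}{\rho n}+5\rho\,s(f-b)\right).$$
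So $\kappa_f(\rho)$ is small when changing far fewer than $1/\rho$ values of $f$ leaves far fewer than $\rho n$ nonzero Fourier coefficients.

**Theorem 4.** *For every finite abelian group $G$ and every $f:G\to\mathbb Z$,*
$$\int_0^1\min\{1,\kappa_f(\rho)\}\,\frac{d\rho}{\rho}\le\frac{8\pi}{\log2}\|f\|_A\le37\|f\|_A .$$

Theorems 1–3 are deduced from this inequality. We do not prove Theorem 2 for general abelian groups. The only step that needs a cyclic group is Proposition 10.

## 2. Two elementary facts, and Theorem 1

For a function $g$ on $G$, let $M_g=(g(x+y))_{x,y\in G}$. This is a convolution matrix with its columns permuted. For complex-valued $g$, its singular values are therefore $n|\hat g(\gamma)|$ and its rank is $k(g)$. We use two standard facts.

**(G)** *If $g$ is rational-valued and $\gamma\in\operatorname{supp}\hat g$ has order $m$, then $\gamma^t\in\operatorname{supp}\hat g$ for all $t$ prime to $m$.*

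Indeed, $\hat g(\gamma^t)$ is a Galois conjugate of $\hat g(\gamma)$.

**(U)** *If $g\ne0$ takes values in any field, then $\operatorname{rk}(M_g)\,s(g)\ge n$.*

Indeed, no column of $M_g$ vanishes. So the supports of a maximal independent set of rows cover $G$.

**Proof of Theorem 1 from Theorem 4.** Let $b:\mathbb Z_p\to\mathbb Q$. If $b$ is constant, then $s(f-b)\ge N$. Otherwise (G) gives $k(b)\ge p-1\ge p/2$. Hence $\kappa_f(\rho)\ge1$ for $1/(5N)\le\rho\le1/2$. Theorem 4 gives $37\|f\|_A\ge\log(5N/2)$. ∎

## 3. Proof of Theorem 4

Let $M$ be an $n\times n$ integer matrix. Write $M[X,Y]$ for its submatrix with rows $X$ and columns $Y$. Choose $X$ and $Y$ at random, including each row with probability $\xi$ and each column with probability $\eta$, all independently. Set
$$r(\xi,\eta)=\mathbb E\operatorname{rk}M[X,Y].$$

We first bound $r$ by the singular values of $M$. We then show that small $r$ produces a low-rank approximation to $M$. Finally we show that the best approximation inherits the symmetry of $M$.

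### 3.1 Random submatrices have small rank

**Lemma 5.** *If $\sigma_1,\dots,\sigma_n$ are the singular values of $M$, then*
$$r(\rho,\rho)\log2\le\sum_j\log(1+\rho^2\sigma_j^2).$$

*Proof.* For any real matrix $B$, the Cauchy–Binet formula gives
$$F_B(z):=\prod_j\bigl(1+z\,\sigma_j(B)^2\bigr)=\sum_{|I|=|J|}z^{|I|}\,(\det B[I,J])^2,\tag{1}$$
where the empty minor is $1$.

Suppose $B$ has integer entries and rank $d$. The coefficient of $z^d$ in (1) is then a positive integer. So the product of the $d$ nonzero singular values is at least $1$. Since $1+\sigma^2\ge2\sigma$, we get $F_B(1)\ge2^d$.

Apply this to $B=M[X,Y]$ with $\xi=\eta=\rho$. A given minor of $M$ of size $i$ survives with probability $\rho^{2i}$. By Jensen's inequality and (1),
$$2^{r(\rho,\rho)}\le\mathbb E\,2^{\operatorname{rk}B}\le\mathbb E\,F_B(1)=F_M(\rho^2).\qquad∎$$

### 3.2 Low-rank models

Fix $\rho\in(0,1]$. A *model* of $M$ is a triple $(U,V,L)$, where $U$ is a set of rows, $V$ is a set of columns, and $L$ is a rational matrix indexed by $U\times V$. Empty sets are allowed.

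An *error* of the model is a position in $U\times V$ where $L$ and $M$ differ. If $\mathcal E$ is the set of errors, the *cost* of the model is
$$\operatorname{rk}L+\rho\,(n-|U|)+\rho\,(n-|V|)+5\rho^2|\mathcal E|.$$
The cost takes finitely many values. We call a model *optimal* if its cost is minimal.

**Lemma 6.** *Some model has cost at most $8r(\rho,\rho)$.*

*Proof.* Write $d(X,Y)=\operatorname{rk}M[X,Y]$. For a row $x$, put
$$\Delta_xd=d(X\cup\{x\},Y)-d(X\setminus\{x\},Y),$$
and define $\Delta^y$ in the same way for a column $y$.

The quantity $\Delta_xd$ is $1$ if row $x$, restricted to $Y$, lies outside the span of the rows in $X\setminus\{x\}$. Otherwise it is $0$. Lying outside this span persists when $Y$ grows, so $\Delta^y\Delta_xd\ge0$.

The expectation of $d$ is affine in each individual inclusion probability. Differentiating gives the Margulis–Russo formulas
$$\partial_\xi r=\mathbb E\sum_x\Delta_xd,\qquad\partial_\eta r=\mathbb E\sum_y\Delta^yd,\qquad\partial_\xi\partial_\eta r=\mathbb E\sum_{x,y}\Delta^y\Delta_xd .$$

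Given $X$ and $Y$, let $d=d(X,Y)$. Choose an invertible $d\times d$ submatrix $M[I,J]$ of $M[X,Y]$. Define
$$U=\{x:d(X\cup\{x\},Y)=d\},\qquad V=\{y:d(X,Y\cup\{y\})=d\},$$
$$L=M[U,J]\,M[I,J]^{-1}M[I,V],$$
with $L=0$ if $d=0$. Then
$$\operatorname{rk}L\le d,\qquad n-|U|\le\sum_x\Delta_xd,\qquad n-|V|\le\sum_y\Delta^yd.$$

Let $(x,y)$ be an error. Then $x\notin I$ and $y\notin J$, and the Schur complement formula shows that $M[I\cup\{x\},J\cup\{y\}]$ is invertible. Thus adding both $x$ and $y$ raises the rank, while adding either one alone does not. This forces $x\notin X$, $y\notin Y$ and $\Delta^y\Delta_xd\ge1$. Consequently $|\mathcal E|\le\sum_{x,y}\Delta^y\Delta_xd$.

The expected cost of this model is therefore at most
$$r+\rho\,\partial_\xi r+\rho\,\partial_\eta r+5\rho^2\,\partial_\xi\partial_\eta r .$$
Average over $(\xi,\eta)\in[0,\rho]^2$. The function $r$ is nondecreasing in each variable and vanishes on the axes. So each of the first three terms has average at most $r(\rho,\rho)$, and the last has average $5r(\rho,\rho)$. ∎

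### 3.3 Uncrossing optimal models

The next step follows a familiar pattern: the minimizers of a submodular function form a lattice, and symmetry then acts on that lattice. This is the principle behind the atoms of Mader and Watkins and Hamidoune's isoperimetric method. The extra difficulty here is that two models may disagree where they overlap.

**Lemma 7.** *Let $(U,V,L)$ and $(U',V',L')$ be optimal. Then $L=L'$ on $(U\cap U')\times(V\cap V')$. Moreover, there are optimal models indexed by $(U\cup U')\times(V\cap V')$ and by $(U\cap U')\times(V\cup V')$.*

*Proof.* Deleting a row or column with $m$ errors increases the cost by at most $\rho-5\rho^2m$. So an optimal model has at most $1/(5\rho)$ errors in each row and each column.

Let $D=L-L'$ on $(U\cap U')\times(V\cap V')$, and let $j=\operatorname{rk}D$. Each row and column of $D$ has at most $2/(5\rho)$ nonzero entries. Let $P$ and $Q$ be the sets of nonzero rows and nonzero columns of $D$. Since $j$ columns span its column space and $j$ rows span its row space,
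$$|P|,\ |Q|\le\frac{2j}{5\rho}.\tag{2}$$

Put $U_0=(U\cap U')\setminus P$ and $V_0=(V\cap V')\setminus Q$. Define $L_1$ on $(U\cup U')\times V_0$ and $L_2$ on $U_0\times(V\cup V')$ by the same rule: use the entry of $L$ where it is defined, and that of $L'$ elsewhere. We compare these two new models with the two old ones.

*Ranks.* Consider the block diagonal matrix $\operatorname{diag}(L,-L')$, and let $\mathbf e_x$ denote coordinate vectors. Multiply on the left by three groups of row vectors:

1. $(\mathbf e_x,\mathbf e_x)$ for $x\in U_0$;
2. $(\mathbf e_x,\mathbf e_x)$ for $x\in P$;
3. $(\mathbf e_x,0)$ for $x\in U$, together with $(0,-\mathbf e_x)$ for $x\in U'\setminus U$.

Multiply on the right by the three analogous groups of column vectors, indexed by $V_0$, $Q$ and $V\cup V'$. The result is
$$\begin{pmatrix}0&0&L_2\\0&D[P,Q]&*\\L_1&*&*\end{pmatrix}.$$
This matrix is block triangular, so
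$$\operatorname{rk}L_1+\operatorname{rk}L_2+j\le\operatorname{rk}L+\operatorname{rk}L'.\tag{3}$$

*Errors.* An error of either new model is an error of at least one old model. An error of both new models lies in $U_0\times V_0$, where $L=L'$, so it is an error of both old models. Hence the sum of the two error counts does not increase.

*Omitted rows and columns.* Summed over the two models, their number increases by exactly $|P|+|Q|$.

By (2) and (3), the sum of the two costs decreases by at least
$$j-\rho(|P|+|Q|)\ge j/5.$$
The old models were optimal, so $j=0$. Thus $P=Q=\varnothing$, and both new models are optimal. ∎

### 3.4 Conclusion

Take $M=M_f$. We claim that
$$\min\{1,\kappa_f(\rho)\}\le\frac{8r(\rho,\rho)}{\rho n}.\tag{4}$$
We may assume $8r(\rho,\rho)<\rho n$. By Lemma 6, an optimal model then has cost less than $\rho n$. So its row and column sets are nonempty.

The matrix $M_f$ is invariant under $(x,y)\mapsto(x+h,y-h)$ for every $h\in G$. These maps therefore permute the optimal models. By Lemma 7, the family of row sets of optimal models is closed under intersection as well as translation.

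The translates of a proper subset of $G$ have empty intersection. Hence every optimal model has $U=G$, and likewise $V=G$. Lemma 7 now shows that the optimal model is unique.

It is therefore invariant, which means that $L(x,y)=b(x+y)$ for some $b:G\to\mathbb Q$. Its cost is
$$k(b)+5\rho^2n\,s(f-b)\ge\rho n\,\kappa_f(\rho).$$
Together with Lemma 6, this proves (4).

Finally, $\int_0^\infty\rho^{-2}\log(1+\rho^2\sigma^2)\,d\rho=\pi\sigma$ for $\sigma\ge0$. So (4) and Lemma 5 give
$$\int_0^1\min\{1,\kappa_f(\rho)\}\frac{d\rho}\rho\le\frac8{n\log2}\sum_\gamma\pi n|\hat f(\gamma)|=\frac{8\pi}{\log2}\|f\|_A .$$
This proves Theorem 4, and with it Theorem 1. ∎

## 4. Integer decompositions

In this section $G$ is any finite abelian group of order $n$, and $f:G\to\mathbb Z$ satisfies $\|f\|_A\le K$.

**Lemma 8.** *Suppose $f=b+e$, where $b$ is rational-valued and $k(b)s(e)\le n/2$. Then $b$ is integer-valued and $\|e\|_\infty\le2K$.*

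*Proof.* Let $q$ be the least positive integer such that $qb$ is integer-valued. Suppose a prime $p$ divides $q$. The reduction of $qb$ modulo $p$ is nonzero, by minimality of $q$. It vanishes wherever $e$ does, and its matrix has rank at most $k(b)$ over $\mathbb F_p$. This contradicts (U), so $q=1$.

Outside $\operatorname{supp}\hat b$ we have $\hat e=\hat f$. Everywhere we have $|\hat e|\le s(e)\|e\|_\infty/n$. Thus
$$\|e\|_\infty\le\|e\|_A\le K+\tfrac12\|e\|_\infty.\qquad∎$$

Define the *weight* of $g:G\to\mathbb Z$ by
$$w(g)=k(g)\,\mathbb E|g|.$$
By (U), $w(g)\ge1$ if $g\ne0$. The indicator of a coset has weight $1$.

**Proposition 9.** *We can write $f=\sum_ig_i$ with each $g_i$ integer-valued and $\sum_iw(g_i)\le e^{CK}$.*

*Proof.* Call an integer $j\ge0$ *good* if $\kappa_f(2^{-j})\le1/4$, and *bad* otherwise. If $j$ is bad, then $\kappa_f\ge1/8$ on $[2^{-j-1},2^{-j}]$. By Theorem 4, the number $B$ of bad indices is at most $428K$.

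For each good $j$, choose $f=b_j+e_j$ with $b_j$ rational-valued and
$$k(b_j)\le2^{-j}n,\qquad s(e_j)\le2^j/20.\tag{5}$$
Also call $-1$ good, with $b_{-1}=f$ and $e_{-1}=0$. Then (5) still holds. By Lemma 8, each $b_j$ is integer-valued and $\|e_j\|_\infty\le2K$. All sufficiently large $j$ are good and have $b_j=0$.

Hence $f$ is the sum of the functions $g=b_i-b_j=e_j-e_i$, taken over pairs $i<j$ of successive good indices. Each such $g$ satisfies
$$\|g\|_\infty\le4K,\qquad\frac{k(g)s(g)}n\le\frac{2^{j-i}}5 .$$
If $j=i+1$, then $g=0$ by (U). There are at most $B$ other pairs, and each has $j-i\le B+1$. The total weight is therefore at most $2KB\,2^B\le e^{CK}$. ∎

## 5. Cyclic groups: proof of Theorem 2

**Proposition 10.** *There is an absolute constant $C_0$ such that $\ell(g)\le C_0\,w(g)^2$ for every $n$ and every $g:\mathbb Z_n\to\mathbb Z$.*

*Proof.* Assume $g\ne0$. Write $G=\mathbb Z_n$, $k=k(g)$, $\delta=\mathbb E|g|$ and $w=k\delta\ge1$. Let $\phi$ be Euler's function.

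**Step 1: a bound depending on $n$.** We show that
$$\ell(g)\le w\,\bigl(n/\phi(n)\bigr)^3.\tag{6}$$

Write $G=\prod_{p\mid n}G_p$ with $G_p=\mathbb Z_{p^{a_p}}$. For $0\le j\le a_p$, let $\pi_{p,j}$ be the operator on functions that replaces the coordinate $x_p$ by its least nonnegative residue modulo $p^j$. It fixes every function of period $p^j$ in that coordinate. Put $\pi_{p,-1}=0$. For a divisor $d=\prod p^{j_p}$ of $n$, set
$$\pi_d=\prod_{p\mid n}\pi_{p,j_p},\qquad\theta_d=\prod_{p\mid n}(\pi_{p,j_p}-\pi_{p,j_p-1}).$$
These operators have three properties:

- $\sum_{d\mid n}\theta_d$ is the identity.
- $\theta_d$ is a combination of the $\pi_c$ with $c\mid d$, with coefficients in $\{0,\pm1\}$.
- $\theta_d$ annihilates a character of order $m$ unless $d\mid m$.

Let $\mathcal D$ be the set of orders of the characters in $\operatorname{supp}\hat g$. By (G), $k=\sum_{m\in\mathcal D}\phi(m)$. For any translate $g'$ of $g$, the three properties give
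$$\ell(g)=\ell(g')\le\sum_{m\in\mathcal D}\sum_{d\mid m}\sum_{c\mid d}\ell(\pi_cg').$$

The function $\pi_cg'$ is constant on the $c$ cosets of $cG$. Its values there are the values of $g'$ at $c$ prescribed points. So the average of $\ell(\pi_cg')$ over all translates is at most $c\delta$.

For divisors $d$ and $m$ of $n$, we have $\sum_{c\mid d}c\le dn/\phi(n)$ and $m\le\phi(m)\,n/\phi(n)$. Using the first bound twice and the second once gives (6).

**Step 2: removing large primes.** We use induction on $n$. Suppose first that all prime factors of $n$ are at most $15w^2$. Mertens' estimate gives $n/\phi(n)\ll\log(15w^2)$. Then (6) yields $\ell(g)\le C_0w^2$ for an absolute constant $C_0$, which we now fix.

Otherwise choose a prime $p\mid n$ with $p>15w^2$. Write $G=G_p\times G'$, and let $H=pG_p\times G'$ be the subgroup of index $p$. For $t\in G_p$, define $g_t:H\to\mathbb Z$ by $g_t(y)=g(t+y)$. The mean $\delta_t=\mathbb E_H|g_t|$ depends only on the class of $t$ modulo $pG_p$. Its average over the $p$ classes is $\delta$.

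We claim that
$$k(g_t-g_{t'})\le\frac k{p-1}\qquad(t,t'\in G_p).\tag{7}$$
Characters of order prime to $p$ are trivial on $G_p$, so they cancel in $g_t-g_{t'}$. Suppose instead that $\gamma\in\operatorname{supp}\hat g$ has order $m$ divisible by $p$. The characters with the same restriction to $H$ as $\gamma$ are $\gamma^{1+im/p}$, for $0\le i<p$. At least $p-1$ of these exponents are prime to $m$. By (G), at least $p-1$ members of $\operatorname{supp}\hat g$ share this restriction. This proves (7).

Call $t$ *light* if $\delta_t<(p-1)/(2k)$, and *heavy* otherwise. The number $h$ of heavy classes satisfies
$$h\le\frac{2wp}{p-1}\le3w<p.$$
So light elements exist. For light $t,t'$, (7) gives $w(g_t-g_{t'})<1$, and hence $g_t=g_{t'}$. Call this common function $u$.

Lightness is invariant under $pG_p$, so $u$ is invariant under $pG_p$ too. Thus $u$ comes from a function $v_0$ on $G'$. Put $\beta=\mathbb E|u|$. Heavy classes have larger mean than light ones, so $\beta\le\delta$.

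Let $t_1,\dots,t_h$ represent the heavy classes, and set $v_i=g_{t_i}-u$ on $H$. Then $g$ is the pullback of $v_0$ to $G$, plus a translate of $v_i$ on each coset $t_i+H$. Therefore
$$\ell(g)\le\sum_{i=0}^h\ell(v_i).$$
Each $v_i$ lives on a smaller cyclic group. By induction, it suffices to prove
$$\sum_{i=0}^hw(v_i)^2\le w^2.\tag{8}$$

Suppose only one $v_i$ is nonzero. Then $g$ is either a pullback of $v_i$, or a translate of its extension by zero. Pullback preserves both $k$ and the mean modulus. Extension by zero multiplies the first by $p$ and divides the second by $p$. So $w(v_i)=w$, and (8) holds.

Suppose at least two are nonzero. Since $v_0$ is a restriction of a translate of $g$, we have $k(v_0)\le k$. Using (7) and $\sum_{i\ge1}\delta_{t_i}=p\delta-(p-h)\beta$, we get
$$T:=\sum_{i=0}^hw(v_i)\le k\beta+\frac k{p-1}\sum_{i=1}^h(\delta_{t_i}+\beta)=\frac{k\,(p\delta+(2h-1)\beta)}{p-1}.$$
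Hence
$$T\le w+\frac{w(2h+1)}{p-1}\le w+\frac{7w^2}{14w^2}=w+\frac12 .$$
Every nonzero weight is at least $1$. So $T\ge2$, which gives $w\ge3/2$, and
$$\sum_iw(v_i)^2\le1+(T-1)^2\le1+\left(w-\tfrac12\right)^2\le w^2 .$$
This proves (8). ∎

**Proof of Theorem 2.** For (a), Propositions 9 and 10 give
$$\ell(f)\le C_0\sum_iw(g_i)^2\le e^{CK}.$$

For (b) we use Helson's theorem [7]: a $\{0,1\}$-valued sequence of Fourier coefficients of a measure on the circle is periodic apart from finitely many terms.

The sequence $\hat\mu$ takes finitely many values. The indicator of each level set is a polynomial in $\hat\mu$, so Helson's theorem applies to it. Hence $\hat\mu=g+h$, where $g$ and $h$ are integer-valued, $g$ has some period $q$, and $h$ has finite support.

Correspondingly $\mu=\mu_1+\mu_2$, where $\mu_1$ is carried by the $q$-th roots of unity and $\mu_2$ has a trigonometric polynomial as its density. These measures are mutually singular, so each has norm at most $K$.

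Since $\|g\|_{A(\mathbb Z_q)}=\|\mu_1\|$, part (a) bounds $\ell(g)$. Now regard $h$ as a function on $\mathbb Z_p$ for large $p$. Its Wiener norm is a Riemann sum tending to $\|\mu_2\|$, so Theorem 1 gives $s(h)\le e^{37K}$. As $|h|\le K$, we obtain $\ell(h)\le Ke^{37K}$. ∎

## 6. Composition operators: proof of Theorem 3

Call a function $\mathbb Z_p\to\mathbb T$ *affine* if it is a constant multiple of a character.

**Proposition 11.** *If $u:\mathbb Z_p\to\mathbb T$ satisfies $\|u^m\|_A\le K$ for all $m\in\mathbb Z$, then $u$ agrees with an affine function outside at most $e^{CK}$ points.*

*Proof.* We may assume $p>16K^2e^{75K}$, since otherwise the assertion is trivial.

The closure of $\{u^m\}$ in $\mathbb T^p$ is a closed subgroup of a torus, so its elements of finite order are dense. All its elements satisfy the hypothesis, and the conclusion is a closed condition. We may therefore assume that $u$ has finite order.

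Such a $u$ is the product of two of its powers, one of order prime to $p$ and one of $p$-power order. It suffices to treat them separately. So let $u$ take values in the group $\Theta$ of $q$-th roots of unity, where either $p\nmid q$ or $q=p^a$ with $a\ge1$.

Let $\Gamma$ be the graph of $u$ in $G=\mathbb Z_p\times\Theta$. Put $f=1_\Gamma$ and $n=pq$. Since
$$f(x,z)=\frac1q\sum_{m=0}^{q-1}u(x)^mz^{-m},$$
we have $\|f\|_A\le K$.

*Case 1: $p\nmid q$.* The group $G$ is cyclic. By Theorem 2, $f$ is a signed sum of at most $e^{CK}$ cosets. Each has the form $\mathbb Z_p\times W$ or $\{x\}\times W$. For all $x$ that do not occur in a coset of the second kind, $f(x,\cdot)$ is the same function. So $u$ is constant on these $x$.

*Case 2: $q=p^a$.* By Theorem 4, there is $\lambda\in[4K^2,4K^2e^{38K}]$ with $\kappa_f(\lambda/p)<1$. Thus $f=b+e$ with $b$ rational-valued and
$$k(b)<\lambda q,\qquad s(e)<\frac p{5\lambda}.$$
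Lemma 8 gives $\|e\|_\infty\le2K$, so $\mathbb E|e|^2\le p/(5n)$. Also $\mathbb E|f|^2=p/n$, and $\hat f=\hat e$ outside $\operatorname{supp}\hat b$. Parseval's identity gives
$$\sum_{\gamma\in\operatorname{supp}\hat b}|\hat f(\gamma)|^2\ge\frac{4p}{5n}.\tag{9}$$

The elements of $G$ of order dividing $p$ form a copy of $\mathbb Z_p^2$. So every character is trivial on some subgroup of order $p$. One such subgroup, $V_0$, lies in $\{0\}\times\Theta$. The others are graphs of characters of $\mathbb Z_p$.

A character that is nontrivial on $V_0$ has order $q$. It has $\phi(q)\ge q/2$ Galois conjugates, all with the same kernel. By (G), there are therefore subgroups $V_1,\dots,V_J\ne V_0$ of order $p$, with $J\le2\lambda$, such that
$$\operatorname{supp}\hat b\subset V_0^\perp\cup\dots\cup V_J^\perp .$$

Let $N_i$ be the largest number of points of $\Gamma$ in a coset of $V_i$. Then
$$\sum_{\gamma\in V_i^\perp}|\hat f(\gamma)|^2=\frac1n\sum_{z\in\Gamma}\frac{|\Gamma\cap(z+V_i)|}p\le\frac{N_i}n .$$
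Since $N_0=1$, (9) gives $N_i\ge p/(4\lambda)>e^{37K}$ for some $i\ge1$.

Thus there is an affine $v:\mathbb Z_p\to\Theta$ for which $S=\{u=v\}$ has more than $e^{37K}$ points. The identity $1_S=q^{-1}\sum_{m=0}^{q-1}(u\bar v)^m$ gives $\|1_S\|_A\le K$. By Theorem 1, $\min(|S|,p-|S|)\le e^{37K}$. Hence $p-|S|\le e^{37K}$. ∎

**Proof of Theorem 3.** Let $D=e^{CK}$ be the bound in Proposition 11. We may assume $p>3D+1$.

For $\chi\in\widehat H$, every power of $\chi\circ\alpha$ has norm at most $K$. So $\chi\circ\alpha$ agrees with an affine function $a_\chi$ outside at most $D$ points. Two distinct affine functions agree at no more than one point. Hence $a_{\chi\chi'}=a_\chi a_{\chi'}$.

By Pontryagin duality, there is a map $\beta:\mathbb Z_p\to H$ with $a_\chi=\chi\circ\beta$ for all $\chi$. It is affine, because characters separate the points of $H$.

Let $\Omega\subset\mathbb T^p$ be the closure of the group $\{\chi\circ(\alpha-\beta):\chi\in\widehat H\}$. Every element of $\Omega$ differs from $1$ at no more than $D$ points. If $\alpha(x)\ne\beta(x)$, then evaluation at $x$ is a nontrivial character of $\Omega$. It therefore differs from $1$ with Haar probability at least $1/2$. Averaging over $\Omega$ gives $|\{\alpha\ne\beta\}|\le2D$. ∎
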